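\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathbf{1}}
\newcommand{\lo}{\underline{\Delta}}
\newcommand{\up}{\overline{\Delta}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}

\title{Directions and multiplicity of geodesics\\ for general passage times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract:} We study planar directed last-passage percolation with i.i.d.\ nonnegative times, assuming only that the time constant is finite. We prove that the shape function is differentiable, and strictly concave outside the percolation cone. For nonatomic times, we deduce that almost surely every infinite geodesic has a direction, every direction has one or two geodesics, and the directions with two geodesics form a countable dense set. A given direction almost surely has exactly one geodesic.\\

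\noindent
{\bf Keywords:} geodesic, last-passage percolation, limit shape, strict concavity.\\

\noindent
{\bf AMS subject classification:} 60K35, 82B43.

\section{Introduction}

In a random environment, a geodesic is a path which optimizes the time collected between its endpoints. Our environment is the directed last-passage percolation (LPP) model: the sites of $\Z^2$ carry i.i.d.\ nonnegative times, and geodesics are up-right paths of maximal total time. When the times have no atom, the geodesics issued from the origin form a tree. We ask which directions the infinite branches of this tree take, and how many branches share a direction.

For exponential times the answer is known. Using the method of Howard and Newman \cite{HN}, Ferrari and Pimentel \cite{FP} showed that each infinite geodesic has a direction and that each direction is taken. Coupier \cite{C} proved that no direction is taken three times, that those taken twice form a countable dense set, and that a fixed direction is taken once. See \cite{JRS0} for a finer description and \cite{B} for the directed landscape. These works rely on exact solvability.

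For other laws the obstacle is the shape function $g$: the results of Georgiou, Rassoul-Agha and Sepp\"al\"ainen \cite{GRS} depend on whether $g$ has corners or linear segments. A recent manuscript of OpenAI \cite{O} excludes both for undirected first-passage percolation with exponential weights. Adapting its first part, Janjigian, Rassoul-Agha and Sepp\"al\"ainen proved that the LPP shape function is differentiable when the times have a moment of order $p>4$, and suggested that $p>2$ should suffice \cite{JRS1}. Under the same hypothesis they excluded three geodesics with a common direction \cite{JRS2}. They also announce a forthcoming proof of strict concavity by the methods of \cite{O} (Remark 3.3 of \cite{JRS2}). To our knowledge it has not appeared.

We obtain the theorems of Ferrari--Pimentel and Coupier for \emph{every} nonatomic law with a finite time constant (Theorem \ref{main}). They follow from Theorem \ref{shape}: as soon as $g$ is finite, it has no corner, and no linear segment except the one found by Durrett and Liggett \cite{DL}.

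Our two arguments on $g$ share their general plan with \cite{O}. For corners, this plan consists of parallel trials joined by one-sided moves, a characteristic length, and a coarse-graining. For segments, it is a contraction estimate for the cost of travel, which involves an area-preserving deformation, truncated costs and an independent spare road. Two further ingredients remove all hypotheses on the law. The first is a distribution-free bound on what a slowly moving path can collect (Proposition \ref{collect}). The second is a comparison with periodic environments, in which a local potential can be built directly (Proposition \ref{potential}). No rate of convergence to the limit shape is needed. To pass to geodesics we use the averaging of \cite{DH,GRS}, and a finite-volume form of the discrete Jacobian and of the analysis of ties in \cite{JRS2}.

The model and the theorems are stated in Section \ref{results}. Sections \ref{gains} and \ref{periodic} develop the two ingredients, and Section \ref{proofs} contains the proofs of the theorems.

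\section{Results}
\label{results}

Let $\omega(z)$, $z\in\Z^2$, be i.i.d.\ nonnegative random variables which are not a.s.\ constant. We write $\omega$ for one of them and $\omega_{\max}\le\infty$ for its essential supremum. From now on, the site $(z_1,z_2)$ is given the coordinates $(t,x)=(z_1+z_2,z_1)$, and $\{t\}\times\Z$ is called \textit{row} $t$. A \textit{path} on an integer interval $[s,t]$ is a $\Z$-valued function $\pi$ with increments in $\{0,1\}$. Its time is
$$
\omega(\pi)=\sum_{s\le r<t}\omega(r,\pi(r)).
$$
Let $G(u,v)$ be the maximal time of a path from the site $u$ to the site $v$. A maximizer is a \textit{geodesic}. Our standing hypothesis is
\begin{equation}
\sup_{n\ge1}\frac1n\,\E\, G(0,(2n,n))<\infty. \tag{H}
\end{equation}
It holds if $\int_0^\infty\P(\omega>t)^{1/2}dt<\infty$, hence if $\E\,\omega^{p}<\infty$ for some $p>2$, and it fails if $\E\,\omega^2=\infty$ (see \cite{M2}, and \cite{BSV} for the size of the time constant). It says that the \textit{shape function}
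$$
g(\theta)=\lim_{t\to\infty}\frac1t\,G(0,(t,\lfloor\theta t\rfloor)),\qquad\theta\in[0,1],
$$
is finite. An \textit{infinite geodesic} is an infinite path $\gamma$ whose finite pieces are geodesics. It starts from the origin unless otherwise stated. It has \textit{direction} $\theta$ if $\gamma(t)/t\to\theta$. The angle $\alpha\in[0,\frac\pi2]$ of \cite{C} corresponds to $\theta=\cos\alpha/(\cos\alpha+\sin\alpha)$.

The closest earlier results are the following. They also cover negative times, under a moment condition. We shall not use them.

\begin{theorem}[Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS1,JRS2}]
Assume $\E\,\omega^p<\infty$ for some $p>4$. Then $g$ is differentiable on $(0,1)$. If moreover $\omega$ has no atom, then a.s.\ no direction has more than two infinite geodesics.
\end{theorem}

Here is our main result.

\begin{theorem}
\label{main}
Assume (H) and that $\omega$ has no atom.
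\begin{enumerate}
\item Almost surely, every infinite geodesic has a direction, and every $\theta\in[0,1]$ is the direction of an infinite geodesic.
\item Almost surely, the directions shared by two infinite geodesics form a countable dense subset of $[0,1]$.
\item Almost surely, no three infinite geodesics share a direction.
\item Each fixed $\theta\in[0,1]$ is a.s.\ the direction of exactly one infinite geodesic.
\end{enumerate}
\end{theorem}

It rests on the next statement, in which atoms are allowed.

\begin{theorem}
\label{shape}
Assume (H).
\begin{enumerate}
\item The function $g$ is differentiable on $(0,1)$.
\item If $g$ is affine on a nontrivial interval, then $g=\omega_{\max}$ on that interval. In particular, $g$ is strictly concave on $[0,1]$ if $\P(\omega=\omega_{\max})=0$.
\end{enumerate}
\end{theorem}

The set $\{g=\omega_{\max}\}$ is the percolation cone. It is a nontrivial interval when $\P(\omega=\omega_{\max})$ is close to $1$ \cite{DL}, so the exception in Part 2.\ is necessary. Since (H) is needed for $g$ to be finite, no hypothesis of Theorem \ref{shape} can be weakened for nonnegative times. We make no claim about the curvature of $g$.

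\section{Collecting rare gains}
\label{gains}

In this section $C$ denotes absolute constants. For a random variable $Y\ge0$, let $(Y_{k,j})_{k,j\in\Z}$ be independent copies of $Y$ and set
$$
L(Y)=\sup_{N\ge1}\frac1N\,\E\max\Big\{\sum_{k=1}^NY_{k,j_k}:\ j_0=0,\ |j_k-j_{k-1}|\le1\Big\}.
$$
By superadditivity the supremum is also the limit. Using the sites $(2k,k+j)$, we see that (H) implies $L(\omega)<\infty$.

An array of identically distributed variables is \textit{$d$-independent} if the entries indexed by each class of $\Z^2$ modulo $d\Z^2$ are independent. The \textit{variation} of a sequence $(j_k)$ is $\sum|j_k-j_{k-1}|$. A \textit{corridor} of length $N$ is a set $\bigcup_{k=1}^N\{k\}\times I_k$, where the $I_k$ are integer intervals, $0\in I_1$, and $I_k\cap I_{k+1}\neq\emptyset$.

\begin{proposition}
\label{collect}
Let $(Y_{k,j})$ be a $d$-independent array with the law of $Y\ge0$, and let $\eta=\P(Y>0)$. Almost surely:
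\begin{enumerate}
\item for $v>0$, the maximum of $\sum_{k=1}^NY_{k,j_k}$ over sequences with $j_0=0$ and variation at most $vN$ is at most $Cd^2L(Y)(v+\sqrt\eta)^{1/2}N+o(N)$;
\item for $v\ge1$, the maximal sum over a corridor of length $N$ with at most $vN$ sites is at most $Cd^2L(Y)vN+o(N)$.
\end{enumerate}
\end{proposition}

We use Martin's theorem on greedy lattice animals \cite{M1}. In an i.i.d.\ array, the maximal sum over connected sets of $n$ sites containing the origin has expectation at most
\begin{equation}
\label{animal}
Cn\int_0^\infty\P(Y>t)^{1/2}dt,
\end{equation}
and, divided by $n$, it converges a.s.\ and in $L^1$ when the integral is finite. The point of Proposition \ref{collect} is that it involves $L(Y)$ instead of this integral, which we will not be able to control.

Let $Y^{[r]}$ denote the maximum of $r$ independent copies of $Y$.

\begin{lemma}
\label{L}
The functional $L$ is homogeneous, countably subadditive and monotone for the stochastic order. Moreover, for integers $r\ge1$:
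\begin{enumerate}
\item[(a)] $\E Y\le L(Y)\le C\int_0^\infty\P(Y>t)^{1/2}dt$;
\item[(b)] if $\P(Y'>t)\le r\,\P(Y>t)$ for all $t>0$, then $L(Y')\le rL(Y)$;
\item[(c)] if $\P(Y>0)\le\frac12$ and $\P(Y_i>t)\le\P(Y>t)^i$ for all $i\ge1$, $t>0$, then $L(\sum_iY_i)\le CL(Y)$;
\item[(d)] $\E[Y;A]\le CL(Y)\P(A)^{1/2}$ for every event $A$;
\item[(e)] $rL(Y)\le CL(Y^{[r^2]})+Cr^4\,\E Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertions are clear, and (a) follows from (\ref{animal}). For (b), write $Y'=\sum_{i\le r}Y'\II_{U=i}$ with $U$ independent and uniform. For (c), note that (a) gives $L(Y_i)\le C2^{-i/2}\E Y$ for $i\ge2$.

Every site of $[r+1,2r]\times[1,r]$ can be reached, so $\E Y^{[r^2]}\le2rL(Y)$ and $r^2\P(Y>4rL(Y))\le1$. Hence $\P(Y>t)\le CL(Y)^2/t^2$, which gives (d).

Cutting the array into $r\times r$ squares gives $rL(Y)\le CL(S)$, where $S$ is a sum of $r^2$ copies of $Y$. If $Y'$ is the second largest of them, then $S\le Y^{[r^2]}+r^2Y'$ and $\P(Y'>t)\le r^4\P(Y>t)^2$. So (e) follows from (a).
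\end{proof}

The main step is carried out in the continuum, where scaling is exact. Consider a marked Poisson process on $\R^2$ with intensity $dt\,dy\,\mu(dm)$, where $\mu$ is a finite measure on $(0,\infty)$ with bounded support. For a continuous piecewise linear $f$ on $[0,T]$ vanishing at both ends, let $m(f)$ be the total mark on its graph. Set
$$
A=\sup_T\frac1T\,\E\max_{\int|f'|\le T}m(f),\qquad A_0=\sup_T\frac1T\,\E\max_{|f'|\le1}m(f).
$$
These constants are finite by (\ref{animal}). By Kingman's theorem they are also the a.s.\ growth rates of the maxima. Area-preserving linear maps preserve the process, so the constraints $\int|f'|\le vT$ and $|f'|\le v$ give the rates $\sqrt vA$ and $\sqrt vA_0$.

\begin{lemma}
\label{poisson}
$A\le CA_0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{collect}]
Completing each of the $d^2$ classes to an i.i.d.\ array, we may assume $d=1$. Forcing sequences and corridors to end in column $0$ changes $v$ by a bounded factor and makes the maxima superadditive. By Kingman's theorem, it is then equivalent to bound their a.s.\ growth rate or their mean, and by monotone convergence we may assume that $Y$ is bounded.

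1. Take $\mu(t,\infty)=\frac12\P(Y>t)$. The $i$-th largest mark in a unit square exceeds $t$ with probability at most $\mu(t,\infty)^i$. So Lemma \ref{L}(c) gives $A_0\le CL(Y)$, and then $A\le CL(Y)$. The largest mark exceeds $t$ with probability at least $\frac14\P(Y>t)$. Splitting $Y$ into four parts as in Lemma \ref{L}(b), it suffices to treat the array of largest marks. By (\ref{animal}), a sequence of variation at most $vN$ visits at most $C\sqrt\eta(1+v)N$ nonempty squares, for large $N$. Their largest marks therefore lie on a graph with $\int|f'|\le C(v+\sqrt\eta)N$. Part 1.\ follows by scaling.

2. Write $L=L(Y)$. The three largest entries of each row of the corridor form three sequences of variation at most $2vN$, to which Part 1.\ applies.

Suppose $|I_k|\in(s/2,s]$, with $s$ a power of $2$. Then $I_k$ lies in a segment $[is,(i+2)s)$. Let $S_s$ be the sum over this segment, and $S_s'$ the same sum without its three largest terms. Scan the segment, stopping and restarting each time the running sum exceeds $u$. If there are at most three stops then $S'_s\le4u$. Hence $\P(S_s'>4u)\le\P(S_s>u)^4$.

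The columns of $[s+1,3s]\times[1,s]$ show that $\E S_s^{[s]}\le3sL$, whence $\P(S_s>u)\le6L/u$ for $u\ge6sL$. Therefore
$$
\int_0^\infty\P(S'_s-24sL>u)^{1/2}du\le CL/s.
$$
For given $s$, the pairs $(k,i)$ lie in a connected set of size at most $vN$, and the array of the $S_s'$ is $2$-independent. By (\ref{animal}), the terms $(S'_s-24sL)^+$ contribute at most $CvNL/s$ in mean, which is summable over $s$. The terms $24sL$ add up to at most $48vNL$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{poisson}]
We use a Lipschitz truncation. Let $R\ge80$ and divide the $y$-coordinate by $R^4$. The two constants become $A'=R^2A$ and $R^2A_0$, and we must bound $m(f)$ when $\int|f'|\le T/R^4$.

Extend $f$ by $0$, and let $O$ be the union of the open intervals $J$ with $\int_J|f'|>|J|$. Then $|O|\le2T/R^4$. If $s\notin O$, the variation of $f$ between $s$ and any $t$ is at most $|t-s|$. So the points of the graph outside $O$, together with one point over each component of $O$, lie on a $1$-Lipschitz graph over $[-T,2T]$. Thus the marks outside $O$ and the seven largest marks over each component contribute at most $21R^2A_0T$ in mean.

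For $\ell\in2^{\Z}$, consider a box with sides $2\ell$ in $t$ and $6\ell$ in $y$. A set of Poisson points of the box is \textit{admissible} if its ordinates, taken in time order, have variation at most $\ell$. Let $M_\ell$ be the largest total mark of an admissible set, and $M_\ell'$ the largest total after the seven largest marks of the set are deleted. Scan the box in time, stopping whenever the points since the last stop contain an admissible set of total mark larger than $u$. As above,
$$
\P(M_\ell'>8u)\le\P(M_\ell>u)^8.
$$
We claim that
\begin{equation}
\label{maximal}
\sum_\ell\P(M_\ell>u\ell)\le80A'/u\qquad\text{for }u\ge80A'.
\end{equation}
Fix finitely many $\ell$. Call $s$ \textit{rich} if for one of them the box $[s+3\ell,s+5\ell]\times[-3\ell,3\ell]$ has $M_\ell>u\ell$, and let $q$ be the probability of this event. Such a mark can be collected over $[s,s+8\ell]$ by a function vanishing at both ends, with variation at most $8\ell$. By Vitali's covering lemma, $A'\ge uq/40$, so $q\le\frac12$. For fixed $s$ the boxes are disjoint, so the sum of their probabilities is at most $-\log(1-q)\le2q$. This proves (\ref{maximal}).

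Let $\tilde f$ equal $f$ outside $O$ and be linear on its components; it is $1$-Lipschitz. Consider a component with length in $(\ell/2,\ell]$ and left end in $[k\ell,(k+1)\ell)$. There are at most two for each $(\ell,k)$. The points over it form an admissible set in the box $[k\ell,(k+2)\ell]\times[(j_k-3)\ell,(j_k+3)\ell]$, where $j_k=\lfloor\tilde f(k\ell)/\ell\rfloor$. Their remaining marks total at most $8RA'\ell+(M'_\ell-8RA'\ell)^+$. The first terms add up to at most $16RA'|O|$. Since $|j_k-j_{k-1}|\le1$, (\ref{animal}) and (\ref{maximal}) bound the mean sum of the second terms by
$$
CT\int_{RA'}^\infty\sum_\ell\P(M_\ell>u\ell)^4du\le CTA'/R^3.
$$
Altogether $A\le21R^2A_0+CA/R$. Take $R$ to be a large absolute constant.
\end{proof}

We close this section with the shape theorem under (H).

\begin{lemma}
\label{st}
We have $L((\omega-M)^+)\to0$ as $M\to\infty$. The function $g$ exists, is concave and continuous on $[0,1]$, and:
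\begin{enumerate}
\item[(a)] $\frac1t\max_{0\le x\le t}|G(0,(t,x))-tg(x/t)|\to0$ a.s.\ and in $L^1$;
\item[(b)] a.s., $G((0,x'),(t,x'+x))\ge tg(x/t)-o(t)$ uniformly in $|x'|\le t$ and $0\le x\le t$;
\item[(c)] for $\varepsilon>0$ and $h\ge h_0(\varepsilon)$, a.s.\ for all large $k$, every path on $[0,kh]$ from the origin satisfies
$\omega(\pi)\le\varepsilon kh+\sum_{i<k}h\,g\big(\frac{\pi((i+1)h)-\pi(ih)}h\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For bounded times, (a) and the properties of $g$ are in \cite{M2}, and $\E G(0,(t,x))\le tg(x/t)$ by superadditivity. Then (b) and (c) follow from the Azuma--Hoeffding inequality, applied row by row, and a union bound; in (c) there are $(h+1)^k$ choices for the positions $\pi(ih)$. By Proposition \ref{collect}, all of this extends to $\omega$ once the first assertion is proved.

Let $g^*<\infty$ be the supremum over $t$ of $\frac1t\E\max_xG(0,(t,x))$. Let $g_0$ be the shape function of $\omega\II_{\omega\le M_0}$. By symmetry and monotone convergence, $g_0(\frac12)\to g^*$ as $M_0\to\infty$. Let $M\ge M_0$ and $Y=(\omega-M)^+$. Given $Y$, the variable $\omega-Y$ stochastically dominates the law of $\omega\II_{\omega\le M_0}$. So we can arrange that $\omega\ge Y+\omega'$ at every site, where $\omega'$ is an i.i.d.\ array with that law, independent of the array $Y$.

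Let the cell $(k,j)$ consist of the sites $(4Rk+2i,2Rk+i+j)$, $0\le i<R$. Take an optimal sequence $(j_k)_{k\le N}$ for the maxima of $Y$ over the cells, and select the sites of those maxima which are positive. Their mean number is at most $CN(R\,\P(\omega>M))^{1/2}$, and the slopes between them are within $\frac1{2R}$ of $\frac12$. Join them by geodesics of $\omega'$, and finish with slope $\frac12$. A junction of $t$ rows has mean time at least $t((1-\frac1R)g_0(\frac12)-\varepsilon)$, minus a constant depending on $M_0$ and $\varepsilon$. Hence
$$
g^*\ge\Big(1-\frac1R\Big)g_0\Big(\frac12\Big)-\varepsilon+\frac1{4R}\limsup_{M\to\infty}L(Y^{[R]}).
$$
So $\limsup_ML(Y^{[R]})\le4g^*$ for every $R$. As $\E Y\to0$, Lemma \ref{L}(e) gives $L(Y)\to0$.
\end{proof}

Given an affine function $\Lambda\ge g$, the \textit{excess} of a path on $[s,t]$ is the additive quantity
$$
X(\pi)=\omega(\pi)-(t-s)\,\Lambda\Big(\frac{\pi(t)-\pi(s)}{t-s}\Big).
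$$
By Lemma \ref{st}(a), for paths on $[0,t]$ starting in a fixed finite set,
\begin{equation}
\label{rate}
\E\max_\pi X(\pi)\le o(t).
\end{equation}

\section{Periodic environments}
\label{periodic}

In this section we assume that $g$ coincides with an affine function $\Lambda\ge g$ exactly on $[\theta_-,\theta_+]$, with $\theta_-<\theta_+$. Fix rationals $\theta_1<\theta_2$ in $(\theta_-,\theta_+)$, with midpoint $\theta_0$. Constants $C$ may now depend on these data, but not on the large integer $w$. For $i=1,2$, define the strip $S_i(w)=\{(t,x):0\le x-\theta_it<w\}$ and the cost of travel
$$
\delta_i(w)=-\lim_{t\to\infty}\frac1t\,\E\max\{X(\pi):\pi\text{ a path on }[0,t]\text{ in }S_i(w)\}.
$$
The limit exists by subadditivity, and is nonnegative by (\ref{rate}). Put $\delta=\delta_1+\delta_2$.

Fix a large integer $c_0$ with $c_0\theta_1,c_0\theta_2\in\Z$. A \textit{slab} is an environment on $c_0w$ consecutive rows which is $w$-periodic in $x$, with i.i.d.\ times in one period. A \textit{word} is a succession of independent slabs, and a \textit{block} is a word of three slabs. Set
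$$
n=3c_0w,\qquad a=n\,\delta(w).
$$
The next statement says that, after subtraction of a local potential, no path gains much more than $a$ in a block.

\begin{proposition}
\label{potential}
One can associate with each block $\Sigma$ an integrable $w$-periodic function $\psi_\Sigma$, and with each pair of blocks a number $Z(\Sigma,\Sigma')\ge0$, so that every path $\pi$ crossing $\Sigma'$ from $x$ to $y$ satisfies
$$
\psi_\Sigma(x)+X(\pi)-\psi_{\Sigma'}(y)\le Z(\Sigma,\Sigma'),
$$
and $L(Z)\le Ca$ when $\Sigma$ and $\Sigma'$ are independent.
\end{proposition}

Three lemmas are needed. An environment is \textit{folded} if it has the law of $(\omega(t,\varphi_t(x)))_{t,x}$ for some deterministic maps $\varphi_t:\Z\to\Z$.

\begin{lemma}
\label{fold}
For any finite family of paths, $\E\max X$ is not larger in a folded environment than in the i.i.d.\ one. In particular, (\ref{rate}) holds in folded environments.
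\end{lemma}

For a word $s$, let $A_s(x,y)$ be the maximal excess of a crossing from $x$ to $y$, and $\bar A_s(x,y)=\max_jA_s(x,y+jw)$. Unless stated otherwise, translates of paths are by multiples of $w$ in $x$.

\begin{lemma}
\label{steer}
One can associate with each slab $\sigma$ integrable $w$-periodic functions $u_\sigma,v_\sigma$ and a number $W(\sigma)\ge0$, with $\E W\le Ca$, such that
\begin{gather}
u_\sigma(x)+v_\sigma(y)\le\bar A_\sigma(x,y)\le u_\sigma(x)+v_\sigma(y)+W(\sigma),\label{rank}\\
A_\sigma(x,y)\ge\bar A_\sigma(x,y)-W(\sigma)\quad\text{if }|y-x-\theta_0c_0w|\le2w.\label{move}
\end{gather}
\end{lemma}

The \textit{value} of a word $s$ is
\begin{equation}
\label{value}
V(s)=\E_{\sigma,\sigma'}\max_{x,y}\big(v_\sigma(x)+\bar A_s(x,y)+u_{\sigma'}(y)\big),
\end{equation}
where the expectation is over two auxiliary independent slabs only.

\begin{lemma}
\label{words}
If $s$ is a word of $m\le6$ slabs, then $L(V(s)^+)\le Ca$.
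\end{lemma}

Let us introduce some more notation. Each row of $S_i(w)$ is one period. Take optimal paths in $S_i(w)$ across many slabs, shift by a uniformly chosen number of slabs, and pass to a weak limit. This gives i.i.d.\ slabs $(\sigma_k)_{k\in\Z}$ and a bi-infinite path in $S_i(w)$, jointly stationary, with mean excess $-c_0w\delta_i(w)\ge-a$ per slab. We call this path a \textit{base path}.

Put $K(\sigma,\sigma')=\max_x(v_\sigma(x)+u_{\sigma'}(x))$. Applying (\ref{rank}) along a base path gives $\E K\ge-Ca$. Put $I(\sigma)=\E_{\sigma'}K(\sigma',\sigma)$ and $O(\sigma)=\E_{\sigma'}K(\sigma,\sigma')$. By (\ref{rank}),
\begin{equation}
\label{Vlow}
V(\sigma_1\cdots\sigma_m)\ge I(\sigma_1)+\sum_{k=2}^mK(\sigma_{k-1},\sigma_k)+O(\sigma_m),
\end{equation}
so $\E V(s)\ge-Ca$ for $m\le6$.

\begin{proof}[Proof of Proposition \ref{potential}]
Let $Q=(W-I-O)^+$. We have $\E(I+O)\ge-Ca$, and $\E(I+O)^+\le Ca$ by (\ref{Vlow}) and Lemma \ref{words}. Hence $\E Q\le Ca$. In each block, mark the slab $\sigma$ with the smallest $Q$. Then $\P(Q(\sigma)>t)\le(Ca/t)^3$, so $L(Q(\sigma))\le Ca$. With $s$ the possibly empty part of $\Sigma$ after $\sigma$, set
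$$
\psi_\Sigma(y)=I(\sigma)+\max_x\big(v_\sigma(x)+\bar A_s(x,y)\big).
$$
Let $\sigma,\sigma'$ be the marked slabs of $\Sigma,\Sigma'$, and $s'$ the subword of $\Sigma\Sigma'$ from $\sigma$ to $\sigma'$ inclusive. Split $\pi$ into its parts $\pi_1,\pi_2,\pi_3$ before, inside and after $\sigma'$, and let $\pi_2$ go from $x'$ to $y'$. By (\ref{rank}),
\begin{align*}
\psi_\Sigma(x)+X(\pi_1)+u_{\sigma'}(x')&\le V(s')-O(\sigma'),\\
X(\pi_2)&\le u_{\sigma'}(x')+v_{\sigma'}(y')+W(\sigma'),\\
v_{\sigma'}(y')+X(\pi_3)&\le\psi_{\Sigma'}(y)-I(\sigma').
\end{align*}
Adding these, we may take for $Z$ the sum of $Q(\sigma')$ and of $V^+$ over all subwords of $\Sigma\Sigma'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fold}]
Unfold one row at a time. Given the other rows, the maximum over the paths using row $t$ has the form $\max_x(c_x+\omega(t,\varphi_t(x)))$. In each fibre of $\varphi_t$, keep one site with the largest $c_x$. The maximum has the law of $\max(c_x+\omega(t,x))$ over the kept sites, which is at most the maximum over all sites.
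\end{proof}

\begin{proof}[Proof of Lemma \ref{steer}]
For a crossing $\pi$ from $x$ to $y$, let $D(\pi)=\bar A_\sigma(x,y)-X(\pi)\ge0$. Let $\pi^i$ minimize $D$ in $S_i(w)$, and set $W=2D(\pi^1)+2D(\pi^2)$. Replace each slab of a base path by an optimal crossing with the same endpoints modulo $w$. The new pieces can be concatenated, so their mean excess is nonpositive by Lemma \ref{fold}. Hence $\E D(\pi^i)\le a$.

Two paths \textit{meet} when they are congruent modulo $w$. Let $\tau=\lceil4w/(\theta_2-\theta_1)\rceil$. Over $\tau$ rows, $\pi^2-\pi^1$ increases by more than $2w$. So during that time $\pi^1$ meets $\pi^2$, and any path meets $\pi^1$ or $\pi^2$. The meeting times of $\pi^1$ and $\pi^2$ cut the slab into intervals. A \textit{mixture} is a path following a translate of $\pi^1$ on the two extreme intervals, and a translate of $\pi^1$ or $\pi^2$ on each inner interval $e$. Exchanging pieces of $\pi^1$ and $\pi^2$ shows that
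$$
\sum_e\big|X(\pi^1|_e)-X(\pi^2|_e)\big|\le D(\pi^1)+D(\pi^2).
$$
Therefore every mixture $\rho$ has $D(\rho)\le W$.

Let $\pi$ realize $\bar A_\sigma(x,y)$. It meets $\pi^1$ or $\pi^2$ at times $t_1\in[\tau,2\tau]$ and $t_2\in[c_0w-2\tau,c_0w-\tau]$. Let $\rho$ be a mixture which meets $\pi$ at both times. Since $D(\rho)\le W$, we have $X(\pi|_{[t_1,t_2]})\le X(\rho|_{[t_1,t_2]})+W$. So the path $\pi'$ obtained by substituting $\rho$ for $\pi$ on $[t_1,t_2]$ has excess at least $\bar A_\sigma(x,y)-W$.

Fix a meeting point $z$ of $\pi^1$ and $\pi^2$ with time in $[3\tau,4\tau]$. Then $\pi'$ visits $z$ modulo $w$. Thus (\ref{rank}) holds if $u_\sigma(x)$ is the best excess from $x$ to $z$, and $v_\sigma(y)$ the best excess from $z$ to $y$, both modulo $w$.

The choice of $\rho$ is free on the intervals contained in $[3\tau,c_0w-3\tau]$. Changing one choice alters the displacement of $\pi'$ by $0$ or $\pm w$. Always choosing $\pi^i$ gives a displacement within $8\tau+w$ of $\theta_ic_0w$. This proves (\ref{move}) if $c_0$ is large.
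\end{proof}

\begin{proof}[Proof of Lemma \ref{words}]
Let $r=40c_0$ and $B=8c_0w$. Build a folded environment by alternating $r$ ordinary slabs with a special layer of $mc_0w$ rows. The $k$-th special layer is cut into the windows
$$
w\lfloor k\theta_0rc_0\rfloor+[iB,(i+1)B),\qquad i\in\Z,
$$
and each window carries its own independent word. A path entering a window by one of its first $w$ sites stays inside it. Let $s_{k,j}$ and $s'_{k,j}$ be the words of the windows $2j$ and $2j+1$.

Choose $(j_k)_{k\le N}$ optimally for the array $V(s_{k,j})^+$, as in the definition of $L$. In layer $k$, use $s_{k,j_k}$ if its value is positive, and $s'_{k,j_k}$ otherwise. At the junction of two ordinary slabs, prescribe the position modulo $w$ to be a maximizer in $K$. At both ends of a chosen word, prescribe maximizers in (\ref{value}) for the two adjacent slabs, and cross the word optimally.

The displacement needed between two special layers is within $5B=rw$ of $r\theta_0c_0w$. By (\ref{move}) it can be achieved with the prescribed classes, losing at most $W$ in each ordinary slab. The chosen words are independent of the ordinary slabs, and the words $s'$ are independent of the choices. So the resulting path has mean excess at least
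$$
\E\sum_{k\le N}V(s_{k,j_k})^+-CaN-O(1).
$$
By Lemma \ref{fold} this is at most $o(N)$.
\end{proof}

\section{Proofs}
\label{proofs}

\subsection{Proof of Theorem \ref{main}}

We use Theorem \ref{shape}, proved in the next two subsections. Thus $g$ is strictly concave and $g'$ is continuous on $(0,1)$. Finite geodesics are a.s.\ unique, so the geodesics issued from a site are ordered from left to right.

\step{Parts 1.\ and 2.} Fix $\theta\in(0,1)$ and $p=g'(\theta)$. Let $F(z)=\max_y(G(z,(N,y))-py)$, and $B_s(t,x)=F(t,x)-F(t+1,x+s)$ for $s=0,1$. Then $\min(B_0,B_1)=\omega$. Choose $N$ uniformly in $\{1,\dots,N'\}$ and let $N'\to\infty$. By telescoping and Lemma \ref{st}(a), $\E B_s(0)\to g(\theta)+(s-\theta)p$.

A subsequential weak limit is a stationary field $(\omega,B_0,B_1)$ with $\E B_s\le g(\theta)+(s-\theta)p$. The $B_s$ are still the increments of a function $F$, which we normalize by $F(0)=0$, and $F(u)-F(v)\ge G(u,v)$. Let $\bar B_s$ be their conditional means given the invariant $\sigma$-algebra. Then $(1-s)\bar B_0+s\bar B_1\ge g(s)$ for all $s\in[0,1]$. Taking expectations forces equality at $s=\theta$, so $\bar B_1-\bar B_0=p$. By Birkhoff's theorem $F(0,x)/x$ converges as $|x|\to\infty$. The limit is invariant under all shifts, because $F(1,x)-F(0,x)=o(x)$, so it equals $-p$.

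The path $\gamma$ from the origin which follows the smaller increment is a geodesic, with $G(0,\cdot)=-F$ along it. Take $x=\gamma(t)-\lfloor\theta t\rfloor$. By Lemma \ref{st},
$$
tg(\theta)-o(t)\le G((0,x),(t,\gamma(t)))\le F(0,x)-F(t,\gamma(t))=-px+tg(\gamma(t)/t)+o(t).
$$
Strict concavity gives $\gamma(t)/t\to\theta$. So a.s.\ every site has geodesics in all rational directions. By ordering and monotone limits, Part 1.\ holds from every site.

Given $\theta<\theta'$, take geodesics with these directions and the site where they separate. Consider the rightmost infinite geodesic which turns left at this site, and the leftmost one which turns right. No infinite geodesic lies between them, so they share a direction in $[\theta,\theta']$. Moreover, by ordering, at each site there is at most one direction for which two geodesics separate. This argument, taken from \cite{C}, proves Part 2.

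\step{Increments.} Fix $\theta\in(0,1)$ and $s\in\{0,1\}$, and put $v_N=(N,\lfloor\theta N\rfloor)$ and $u_r=(r,sr)$. We claim that, in probability as $r\to\infty$,
\begin{equation}
\label{slope}
\limsup_{N\to\infty}\Big|\frac{G(0,v_N)-G(u_r,v_N)}r-g(\theta)-(s-\theta)g'(\theta)\Big|\longrightarrow0.
\end{equation}
Let $z$ and $z'$ be the sites of row $Kr$ on the geodesics to $v_N$ from $0$ and from $u_r$. The numerator lies between $G(0,z')-G(u_r,z')$ and $G(0,z)-G(u_r,z)$. For large $N$, both geodesics are trapped between infinite ones with rational directions close to $\theta$. By Lemma \ref{st}(a), the two bounds divided by $r$ tend to
$$
Kg\Big(\theta+\frac{s-\theta}K\Big)-(K-1)g(\theta)\quad\text{and}\quad Kg(\theta)-(K-1)g\Big(\theta+\frac{\theta-s}{K-1}\Big).
$$
Letting $K\to\infty$ gives (\ref{slope}).

For $z=(t,x)$, let $\Delta(z,y)=G((t,x+1),(N,y))-G((t,x),(N,y))$. It is nondecreasing in $y$, by path crossing. The geodesic from $(t-1,x)$ to $(N,y)$ steps to the right if and only if $\Delta(z,y)>0$. Omitting $y$, we have
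\begin{equation}
\label{rec}
\Delta(t,x)=\omega(t,x+1)-\omega(t,x)+\Delta(t+1,x+1)^+-\Delta(t+1,x)^-.
\end{equation}
Let $\lo(z,\theta)$ and $\up(z,\theta)$ be the lower and upper limits of $\Delta(z,y)$ as $N\to\infty$ and $y/N\to\theta$. Let $\gamma$ be an infinite geodesic from $u=(t-1,x)$ with direction in $(0,1)$. For either successor $u'$ of $u$, the difference $G(u',(N,\gamma(N)))-G(u,(N,\gamma(N)))$ is nonpositive and nondecreasing in $N$. So $\Delta(z,\gamma(N))$ has a finite limit. Hence $\lo$ and $\up$ are finite, and
\begin{equation}
\label{mono}
\up(z,\theta)\le\lo(z,\theta')\qquad\text{for }0<\theta<\theta'<1.
\end{equation}
If two geodesics with direction $\theta$ separate at $(t-1,x)$, then $\lo(z,\theta)\le0\le\up(z,\theta)$. Finally, since $\omega$ has no atom, (\ref{rec}) shows:
\begin{itemize}
\item[$(*)$] if $\Xi\subset(0,1)$ is a countable set determined by the rows after $t$, then a.s.\ $\lo(z,\theta)\neq0$ and $\up(z,\theta)\ne0$ for all $\theta\in\Xi$ and all $z$ in row $t$.
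\end{itemize}

\step{Part 4.} Let $\theta\in(0,1)$. By (\ref{slope}) and (\ref{mono}), the average of $(\up-\lo)((r,x),\theta)$ over $0\le x<r$ is at most $g'(\theta-\varepsilon)-g'(\theta+\varepsilon)+o(1)$ in probability. By stationarity, $\lo(z,\theta)=\up(z,\theta)$ a.s. This value is nonzero by $(*)$, so no two geodesics with direction $\theta$ separate.

For the direction $0$, let $\Delta_0(z)=\lim_{\theta\downarrow0}\lo(z,\theta)$. With $v=(N,y)$ we have
$$
\sum_{t=1}^r\Delta((t,0),y)^+=G(0,v)-G((r,0),v)-\sum_{t=0}^{r-1}\omega(t,0).
$$
By (\ref{slope}), the average of $\Delta_0(t,0)^+$ is at most $g(\theta)-\theta g'(\theta)-g(0)+o(1)$, which is arbitrarily small. So $\Delta_0\le0$ a.s., and $\Delta_0\neq0$ as in $(*)$. Hence a geodesic with direction $0$ never steps to the right. The direction $1$ is symmetric.

\step{Part 3.} Let $\Xi_t$ be the set of $\theta\in(0,1)$ such that either two geodesics with direction $\theta$ start from a site in row $t$ or later and separate there, or $\lo(z,\theta)<\up(z,\theta)$ for some $z$ in row $t$. It is countable by (\ref{mono}), and determined by the rows after $t$.

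Suppose that distinct geodesics $\gamma^1\le\gamma^2\le\gamma^3$ share a direction $\theta$. Then $\theta\in(0,1)$. Let $z_1$ be the left successor of the site where $\gamma^1,\gamma^2$ separate, and $z_3$ that of the site where $\gamma^2,\gamma^3$ separate. Their rows are different; call them $t<t'$. Then $\theta\in\Xi_t$, so $\lo<0<\up$ at the earlier site, by $(*)$. By (\ref{rec}), every later row contains a site with $\lo<\up$, so $\theta\in\Xi_{t'}$ too. Hence, for some rational $c>0$ and some integer $T$,
\begin{equation}
\label{margin}
\theta\in[c,1-c],\qquad t'\le T,\qquad\lo(z_1,\theta)<-c,\qquad\up(z_3,\theta)>c.
\end{equation}
Fix $c$ and $T$. We show that this event has probability zero.

For $y^-\le y\le y^+$ and a site $s=(t,x+1)$, consider the Jacobian of \cite{JRS2},
$$
J(s,y)=\big[\Delta((t,x),y^-)^--\Delta((t,x),y)^-\big]\,\big[\Delta(s,y^+)^+-\Delta(s,y)^+\big]\ge0.
$$
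Let $\mathcal D_r=\{(t,x):0<x<t\le r\}$. We first prove
\begin{equation}
\label{glimm}
\sum_{s\in\mathcal D_r}\max_yJ(s,y)\le\Big(\sum_{x=0}^{r-1}\big[\Delta((r,x),y^+)-\Delta((r,x),y^-)\big]\Big)^2.
\end{equation}
For $y^-\le i<y^+$, write $\Delta(z,i+1)-\Delta(z,i)=m_i(z)=p_i(z)+q_i(z)$, where $p_i$ is the increase of $\Delta^+$ and $q_i$ is the decrease of $\Delta^-$. Then $p_i(z)q_j(z)=0$ for $i<j$, and $m_i(t-1,x)=p_i(t,x+1)+q_i(t,x)$ by (\ref{rec}). In analogy with Glimm's interaction potential \cite{G}, set
$$
Q_t=\sum_{i<j}\ \sum_{0\le x<x'<t}m_i(t,x)\,m_j(t,x').
$$
Expanding gives $Q_t-Q_{t-1}\ge\sum_{x=0}^{t-2}\sum_{i<j}q_i(t,x)p_j(t,x+1)$. The inner sum is at least $J((t,x+1),y)$ for every $y$. Summing over $t$ gives (\ref{glimm}).

Next, assume (\ref{margin}). Let $y=\gamma^2(N)$ and $y^\pm=\lfloor\theta^\pm N\rfloor$, with $0<\theta^-<\theta<\theta^+<1$. We claim that, for large $N$,
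\begin{equation}
\label{area}
\sum_{s\in\mathcal D_T}J(s,y)\ge c^2.
\end{equation}
Let $\varphi=G(\cdot,(N,y))-G(\cdot,(N,y^-))$ and $\chi=G(\cdot,(N,y^+))-G(\cdot,(N,y))$, shifted to vanish at the origin. Both are nondecreasing along rows. Along $\gamma^2$, $\varphi$ is nondecreasing and $\chi$ is nonincreasing. By (\ref{mono}) and (\ref{margin}), $\varphi>c$ and $\chi<-c$ at $(T,\gamma^2(T))$. On the other hand, $\varphi\le0$ along the geodesic to $(N,y^-)$, and $\chi\ge0$ along the geodesic to $(N,y^+)$.

So for $b\in(0,c)$ and $b'\in(-c,0)$, the set of sites with $0\le x\le t\le T$, $\varphi>b$ and $\chi<b'$ is nonempty and contained in $\mathcal D_T$. Let $s$ be one of its earliest sites, with left and right predecessors $s_l$ and $s_r$. Monotonicity of $\Delta$ gives $\chi(s_l)\le\chi(s)$ and $\varphi(s_r)\ge\varphi(s)$. As $s_l$ and $s_r$ are not in the set,
$$
(b,b')\in[\varphi(s_l),\varphi(s)]\times[\chi(s),\chi(s_r)].
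$$
This rectangle has area $J(s,y)$, which proves (\ref{area}).

Now let $[\theta^-,\theta^+]$ range over the intervals $[k\varepsilon,(k+3)\varepsilon]$ contained in $[\frac c2,1-\frac c2]$, with $\varepsilon$ small. Let $\mathcal N_r$ be the number of sites of $\mathcal D_{r-T}$ at which the translate of the event (\ref{margin}) occurs. By (\ref{slope}), (\ref{glimm}) and (\ref{area}), in probability,
$$
\frac{c^2\mathcal N_r}{(T+1)^2r^2}\le\sum_k\big(g'(k\varepsilon)-g'((k+3)\varepsilon)\big)^2+o(1).
$$
The sum tends to $0$ with $\varepsilon$, because $g'$ is monotone and continuous. So $\E\mathcal N_r=o(r^2)$, and the event has probability zero.\qed

\subsection{Proof of Part 1.\ of Theorem \ref{shape}}

The idea is that, at a corner, a path loses an amount of order $w$ whenever it moves sideways by $w$, and also whenever it stays too long in a strip of width $w$. Proposition \ref{collect} shows that rare gains cannot make up for these losses.

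Suppose that $g$ has left and right derivatives $\beta+\kappa$ and $\beta-\kappa$ at $\theta\in(0,1)$, with $\kappa>0$. The \textit{offset} of $(t,x)$ is $x-\theta t$, and $S(r)$ is the strip of sites with offset in $[-r,r]$. In this subsection, translates are by arbitrary lattice vectors. Let $X$ be the excess for the supporting line of slope $\beta$. Let $X_\pm(\pi)$ be $X(\pi)$ plus or minus $\kappa$ times the increase of the offset along $\pi$. These are the excesses for the two extreme supporting lines, so they satisfy (\ref{rate}).

Since $g(\theta+s)=g(\theta)+(\beta-\kappa)s+o(s)$ as $s\downarrow0$, Lemma \ref{st}(a) provides cheap \textit{connectors}. Precisely, given $R$ and $\varepsilon$, there is an integer $D$ such that for large $w$ the maximum of $X_+$ between two sites $Dw$ rows apart, with an offset increase in $[0,Rw]$, has mean at least $-\varepsilon w$.

\step{Step 1: the time scale.} A strip is \textit{blocked} on a time interval if, on some subinterval, every path in the strip has $X<-2\kappa w$. Let $\tau$ be the first $t$ such that $S(4w)$ is blocked on $[0,t]$. As $g(\theta)\ge\E\omega$ and $\omega$ is not constant, a long stretch of small times blocks the strip, so $\tau<\infty$ a.s. Let $n_0$ be the least integer with $\P(\tau\le n_0)\ge\frac12$. Since $\omega\ge0$, $n_0\to\infty$ with $w$.

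Up to time $\min(\tau,n_0)-1$ there is a path in $S(4w)$ with $X\ge-2\kappa w$. Skip $Cw$ rows and restart in a translate of $S(4w)$ centered within $1$ of offset $0$. Since $\omega\ge0$ and $0<\theta<1$, successive paths can be joined inside $S(5w)$ at cost at most $Cw$. A cycle has mean length at least $n_0/2$, so we get a path in $S(5w)$ which loses at most $Cw/n_0$ per row. Cutting it into pieces of length $t$ and using the law of large numbers, we obtain for every $t$
\begin{equation}
\label{travel}
\E\max\{X_\pm(\pi):\pi\text{ a path on }[0,t]\text{ in }S(6w)\}\ge-Cwt/n_0.
\end{equation}

\step{Step 2: fixed endpoints.} Fix $R$ and $K'$. Let $T=T(u,v)$ be the maximum of $X_+$ over paths from $u$ to $v$ in $S(Rw)$. We claim that, uniformly over the pairs $(u,v)$ with $\E T\ge-K'w$,
\begin{equation}
\label{pinned}
L(T^+)=o(w)\qquad\text{as }w\to\infty.
\end{equation}
Fix $r$. Stack layers having the duration of $T$, separated by $Dw$ rows. In layer $k$, place independent copies of $T$ in translates of the strip centered within $1$ of the offsets $(i+2(r+1)k)(2R+2)w$, $i\in\Z$. Arrange them in consecutive groups of $r+1$. Any copy of group $j$ can be joined to any copy of the groups $j-1,j,j+1$ of the next layer by a connector. Its mean cost is an arbitrarily small multiple of $w$ if $D$ is large.

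In each group, use the best of the first $r$ copies if it is positive, and the last copy otherwise. Choosing the groups optimally for the variables $(T^+)^{[r]}$, (\ref{rate}) gives
$$
L((T^+)^{[r]})\le K'w+o(w).
$$
Alternatively, stay in group $0$, and use the last copy only if none of the first $r$ exceeds $\varepsilon w$. With $p=\P(T>\varepsilon w)$, (\ref{rate}) gives $\varepsilon-(\varepsilon+K')(1-p)^r\le o(1)$. As $r$ is arbitrary, $p\to0$. Lemma \ref{L}(d) now gives $\E T^+=o(w)$, and Lemma \ref{L}(e) gives (\ref{pinned}).

\step{Step 3: arbitrary endpoints.} Fix an integer $K$ and let $n_1=Kn_0$. Let $\mathcal B$ be the part of $S(4w)$ with $0\le t\le3n_1$. The \textit{gain} of a path is $\max(X_+,X_-)$. Let $Y\ge0$ be the largest gain of a path contained in $\mathcal B$. We claim that
\begin{equation}
\label{free}
L(Y)=o(w).
\end{equation}
The two signs are treated alike, so for this step let $Y$ be defined with $X_+$ only.

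Let $0<\varepsilon'\ll\varepsilon$ and $\ell=\lceil\varepsilon'n_0\rceil$. Take connectors of cost $\varepsilon'w$ for offset increases up to $30w$, and $R=D+30$. Let $e_i$ be a site of row $i\ell-2Dw$ with offset within $1$ of $-20w$. Let $f_i$ be a site of row $(i+1)\ell+2Dw$ with offset within $1$ of $20w$. For $z\in\mathcal B$, let $i(z)$ be the index $i$ such that the row of $z$ is in $[i\ell,(i+1)\ell)$.

One can go from $e_{i(z)}$ to $z$ by a connector, a translate of $S(6w)$ centered near $-12w$, and a second connector. By (\ref{travel}), $\E T(e_{i(z)},z)\ge-\varepsilon w/4$. With (\ref{pinned}), this gives $\P(T(e_{i(z)},z)\ge-\varepsilon w)\ge\frac12$ for large $w$. The same holds for $T(z,f_{i(z)})$. Similarly, $\E T(e_i,f_{i'})\ge-K'w$ for the boundedly many pairs $i\le i'$, with $K'$ independent of $w$.

We now apply Ottaviani's argument twice. On $\{Y>u\}$, choose a path with $X_+>u$ whose starting site $z$ is as late as possible. This choice does not depend on the rows before $z$. So with probability at least $\frac12\P(Y>u)$, there are $z'\in\mathcal B$ and $i\le i(z')$ with $T(e_i,z')>u-\varepsilon w$. The earliest such $z'$ is determined by the rows before it. Therefore
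$$
\P(Y>u)\le4\,\P\Big(\max_{i\le i'}T(e_i,f_{i'})>u-2\varepsilon w\Big).
$$
By Lemma \ref{L}(b) and (\ref{pinned}), $L(Y)\le8\varepsilon w+o(w)$. This proves (\ref{free}).

Let $\hat Y$ be the largest sum of $(\text{gain}-\kappa w/2)^+$ over families of paths in $\mathcal B$ using disjoint sets of rows. Scanning the rows, we see that $i$ such paths with gains above $u$ exist with probability at most $\P(Y>u)^i$. By Lemma \ref{L}(c) and (\ref{free}), $L(\hat Y)=o(w)$.

\step{Step 4: conclusion.} Let $\Gamma$ be a geodesic from $0$ to $(Nn_1,\lfloor\theta Nn_1\rfloor)$. Cut it into pieces, ending a piece as soon as its offset has changed by at least $w$ or it has lasted $2n_1$ rows. The number $P$ of pieces satisfies $N/2\le P\le n_1N$.

Attach to $(k,j)$ the pieces which start in the rows $[kn_1,(k+1)n_1)$ with offset in $[jw,(j+1)w)$. They lie in the translate of $\mathcal B$ by $(kn_1,\lfloor\theta kn_1\rfloor+jw)$, which defines a copy $\hat Y_{k,j}$ of $\hat Y$. Divide $[(k+1)n_1,(k+2)n_1]$ into $K$ intervals $[s,s+n_0]$. Let $E_{k,j}$ be the event that none of the $K$ strips $S(4w)+(s,\lfloor\theta s\rfloor+jw)$ is blocked on its interval. Then $\P(E_{k,j})\le2^{-K}$.

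For a piece whose offset changes by at least $w$, $X$ is at most its gain minus $\kappa w$. For a piece of $2n_1$ rows, outside $E_{k,j}$, $X$ is at most $-2\kappa w$ plus the gains of two disjoint subpaths. In all cases $X$ is at most the gain, and at most one piece of $2n_1$ rows is attached to each $(k,j)$. Hence
$$
X(\Gamma)\le\kappa w-\frac{\kappa w}2P+\sum_{(k,j)\text{ used}}\big(\hat Y_{k,j}+\kappa w\,\II_{E_{k,j}}\big).
$$
The indices used lie in a corridor with at most $N+2P\le4P$ sites, and both arrays are $10$-independent. By Proposition \ref{collect}, the sum is at most $CP(L(\hat Y)+\kappa w2^{-K/2})+o(N)$, with $C$ absolute. Choosing $K$ and then $w$ large, we get $X(\Gamma)\le-\kappa wN/8+o(N)$ a.s. This contradicts Lemma \ref{st}(a).\qed

\subsection{Proof of Part 2.\ of Theorem \ref{shape}}

If $\omega_{\max}<\infty$, Lemma \ref{L}(a) gives $g\le\omega_{\max}-\varepsilon+C\varepsilon\,\P(\omega>\omega_{\max}-\varepsilon)^{1/2}$. So $g<\omega_{\max}$ when there is no atom at $\omega_{\max}$, and only the first assertion needs proof. If it fails, we are in the setting of Section \ref{periodic} with $g(\theta_1)<\omega_{\max}$. We shall prove, as $w\to\infty$ through multiples of $3$, the two incompatible estimates
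\begin{equation}
\label{two}
\delta(w)\ge cw^{-2}\quad(c>0)\qquad\text{and}\qquad\delta(11w)=o(\delta(w)).
\end{equation}
Given blocks $(\Sigma_k)$ and a path $\pi$ whose part $\pi_k$ crosses $\Sigma_k$ from $x$ to $y$, write $Z_k=Z(\Sigma_{k-1},\Sigma_k)$ and
$$
\xi_k(\pi)=\psi_{\Sigma_{k-1}}(x)+X(\pi_k)-\psi_{\Sigma_k}(y),\qquad d_k(\pi)=Z_k-\xi_k(\pi)\ge0.
$$
We call $d_k$ the \textit{defect}. The sum of the $\xi_k$ is the excess, up to two boundary terms, and $\xi_k\ge-d_k$. A base path $\gamma$ has $\E d_k(\gamma)\le Ca$.

\step{Step 1: the lower bound.} Take a base path $\gamma$ in $S_1(w)$. Independently with probability $q=1/(nw)$, replace each of the $nw$ variables of each block by its maximum with a fresh copy. The new law of two blocks has density at most $(1+q)^{2nw}\le e^2$ with respect to the old one. By Proposition \ref{potential}, the new mean excess of $\gamma$ per block is at most $Ca$.

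The old mean time per row along $\gamma$ is at most $g(\theta_1)$, and $s\mapsto\E(\omega-s)^+$ is convex and nonincreasing. By Jensen's inequality, the new mean excess per block is at least $-a+qn\,\E(\omega-g(\theta_1))^+$. The last expectation is positive, so $wa$ is bounded below. This is the first estimate in (\ref{two}).

\step{Step 2: straight paths are almost free.} A path is \textit{straight} with slope $\theta$ if $\pi(t)-\theta t$ stays within $w$ of its initial value. For independent blocks $\Sigma_0,\dots,\Sigma_m$, let $H^\pm$ be the maximum of $\sum_{k=1}^m\xi_k$ over straight paths with slope $\theta_\pm$. We claim that, for all fixed $m$ and $b>0$,
\begin{equation}
\label{straight}
\E\max(H^\pm,-ba)\ge-o(a)\qquad\text{as }w\to\infty.
\end{equation}
Since $H^\pm\le\sum Z_k$, this implies $\P(H^\pm\le-ba)\le Cm/b$ for large $w$.

We treat $\theta=\theta_-$, the other case being symmetric. Let $\Gamma$ be a geodesic of the original environment from $0$ to $(T,\lfloor\theta T\rfloor)$, where $T=Nmn$. Then $X(\Gamma)=o(N)$ a.s. Let $h=w/3$ and $D_i=\Gamma((i+1)h)-\Gamma(ih)-\theta h$. As $\theta$ is an endpoint of the segment, for each $\varepsilon>0$ there is $\kappa>0$ with $g(s)\le\Lambda(s)-\kappa(\theta-\varepsilon-s)^+$ on $[0,1]$. By Lemma \ref{st}(c), if $w$ is large then $\sum D_i^-\le2\varepsilon T$ for all large $N$. Since $|\sum D_i|\le1$, we get $\sum|D_i|\le5\varepsilon T$.

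For $U\in\{0,\dots,h-1\}$, define the labels $J_i=\lfloor(\Gamma(ih)-\lfloor\theta ih\rfloor+U)/h\rfloor$, with $J_i=0$ for $i<0$. Then $|J_{i+1}-J_i|\le1$, and its average over $U$ is at most $(|D_i|+1)/h$. So there is $v=v(w)\to0$ such that, a.s.\ for all large $N$, the labels have variation at most $vN$ for some $U$. The estimates below hold for all $U$ simultaneously.

In a row $t\in[ih,(i+1)h)$, the path $\Gamma$ lies in the window of $w$ sites
$$
(J_i-1)h\le x-\lfloor\theta t\rfloor+U<(J_i+2)h.
$$
Extend the times of this window periodically to the whole row. This produces a sequence of blocks in which $\Gamma$ has the same excess. For any \emph{deterministic} sequence of labels, these blocks are i.i.d.

Group the blocks into $N$ \textit{periods} of $m$ blocks. Let $j_p$ be the label at the start of period $p$, and $\Xi_p$ the sum of the $\xi_k(\Gamma)$ over this period. Then $\sum_p\Xi_p=o(N)$ in probability, because the boundary terms are bounded by a maximum of $O(N)$ identically distributed integrable variables.

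Call period $p$ \textit{calm} if the label is constant on it and on the preceding block. Let $H_{p,j}$ be the value of $H^-$ for the constant label $j$. In a calm period $\Gamma$ is straight, so $\Xi_p\le H_{p,j_p}$. In any period, the increments of the label on these $m+1$ blocks follow one of boundedly many patterns. So $\Xi_p\le\sum_{s=1}^SZ^{s}_{p,j_p}$, where $s$ runs over the pairs formed by a pattern and a block of the period. Each $(Z^s_{p,j})$ is a $d$-independent array with the law of $Z$, and $S,d$ do not depend on $w$.

For $B>0$, let $f(u)=\min(\max(u,-ba),Ba)$. In all cases,
$$
\Xi_p\le f(H_{p,j_p})+(b+B)a\,\II_{p\text{ not calm}}+\sum_{s=1}^S\big(Z^s_{p,j_p}-Ba/S\big)^+.
$$
We sum over $p$ and divide by $N$. For a deterministic sequence $(j_p)$, the variables $f(H_{p,j_p})$ are bounded, identically distributed and $1$-dependent. The number of sequences of variation at most $vN$ grows at an exponential rate which vanishes with $v$. By Hoeffding's inequality, the first terms contribute at most $\E f(H^-)+o(a)$. At most $2vN$ periods are not calm. Finally $\P(Z>Ba/S)\le CS/B$, and Proposition \ref{collect} applies to the last terms. Letting $N\to\infty$,
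$$
0\le\E f(H^-)+o(a)+CSd^2a\,\big(v+\sqrt{S/B}\,\big)^{1/2}.
$$
Letting $w\to\infty$ and then $B\to\infty$ proves (\ref{straight}).

\step{Step 3: two operations on paths.} Fix $i\in\{1,2\}$ and write $\theta_i=(1-\lambda)\theta_-+\lambda\theta_+$. The offset of $(t,x)$ is now $x-\theta_it$. Let $\pi^\pm$ be straight paths with slopes $\theta_\pm$ across the same blocks.

\textit{Interpolation.} There is a path $\rho$ with offsets in $[0,5w)$ such that
$$
\sum_k\xi_k(\rho)\ge(1-\lambda)\sum_k\xi_k(\pi^-)+\lambda\sum_k\xi_k(\pi^+).
$$
Indeed, let $U$ be uniform on $[0,1]$ and let $\varphi$ interpolate linearly the values $\varphi(\ell w)=w\lfloor\ell\lambda+U\rfloor$, $\ell\in\Z$. Put $\rho=\pi^-+\varphi(\pi^+-\pi^-)$. Each step of $\rho$ is a translate of the step of $\pi^+$ with probability $\lambda$, and of the step of $\pi^-$ otherwise. So the inequality holds for some $U$. As $|\varphi(y)-\lambda y|\le w$, the offsets of $\rho$ lie in an interval of length $4w$. It remains to translate $\rho$.

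\textit{Connection.} Let $\pi,\pi'$ cross block $k$ with offsets in $[0,11w)$. Then there is a path lying between them, from the start of $\pi$ to the end of $\pi'$, with defect at most
$$
d_k(\pi)+d_k(\pi')+d_k(\pi^-)+d_k(\pi^+).
$$
Indeed, exchanging parts of two paths at common sites preserves the sum of their defects, which are nonnegative. If $\pi$ and $\pi'$ share a site, switch there. If $\pi<\pi'$ then, $c_0$ being large, a translate of $\pi^+$ starts to the left of $\pi$ and ends to the right of $\pi'$; take $\min(\max(\pi,\pi^+),\pi')$. If $\pi>\pi'$, use $\pi^-$ in the same way.

\step{Step 4: a better path in a wider strip.} Fix $m\ge8$. Take two independent \textit{lanes} $(\Sigma_k,\gamma)$ and $(\Sigma_k',\gamma')$, each made of i.i.d.\ blocks and a base path in $S_i(w)$. Translate $\gamma'$ by $10w$. Build a folded environment as follows. Offsets below $5w$ carry the first lane, and offsets from $10w$ on carry the second. The middle zone carries the first lane in the blocks $k\equiv-1,0,1$ modulo $m$, and the second lane otherwise.

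The \textit{gate} $p$ is the boundary between the blocks $pm$ and $pm+1$. Consider the two sequences
$$
(\Sigma_{pm};\Sigma_{pm+1},\Sigma'_{pm+2},\Sigma'_{pm+3})\quad\text{and}\quad(\Sigma'_{pm-3};\Sigma'_{pm-2},\Sigma_{pm-1},\Sigma_{pm}).
$$
The \textit{toll} of the gate is the sum, over both sequences and both slopes $\theta_\pm$, of the least total defect of a straight path across the last three blocks.

Starting on $\gamma$ at the gate, one can connect to an interpolated path in the middle zone, follow it for one block, and connect to $\gamma'$. In the same way one can return from $\gamma'$ to $\gamma$ in the three blocks before the gate. The defect of such a switch is at most twice the toll, plus the defects of $\gamma$ and $\gamma'$ in the blocks where they are left or joined.

By Step 2 for three blocks, there is $b_0=b_0(m)$ such that for large $w$ the toll exceeds $b_0a$ with probability at most $1/(2m)$. Call a gate \textit{safe} if the conditional probability of this event, given the first lane, is at most $1/m$. Gates are safe independently, each with probability at least $\frac12$.

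A period between two consecutive gates is \textit{good} if, in the first lane, six quantities exceed $-ba$: the variables $H^\pm$ of the period, and the one-block variables $H^\pm_k$ of its first and last blocks. The safe gates cut time into \textit{stretches}. A stretch is \textit{clean} if all its periods are good. The probability $q$ that a given period is not in a clean stretch satisfies, for large $w$,
$$
q\le\sum_{j\in\Z}\min(Cm/b,2^{-|j|}),
$$
which tends to $0$ as $b\to\infty$.

We now define a stationary path in $S_i(11w)$ which agrees with $\gamma$ at the safe gates. For each of three cases, we bound the contribution to the mean of $\sum\xi_k$ over one period. The constants $C$ do not depend on $m$ or $b$.
\begin{itemize}
\item In each period of a clean stretch, connect from $\gamma$ to the interpolated path in the first block, follow it, and connect back in the last block. By (\ref{straight}) and Lemma \ref{L}(d),
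$$
\E[H^\pm;\text{clean}]\ge\E\max(H^\pm,-ba)-\E\Big[\sum Z_k;\text{not clean}\Big]\ge-o(a)-Cm\sqrt q\,a.
$$
The two connections cost at most $Ca$ in mean, since
$$
\E[Z_k-H_k^\pm;\text{clean}]\le\E[Z_k-\max(H_k^\pm,-ba)]\le Ca.
$$
\item If the stretch is not clean and the tolls at both ends are at most $b_0a$, switch to $\gamma'$, follow it, and switch back. Since $\gamma'$ is independent of the first lane, the mean defect is at most $Ca+q(Cm+4b_0)a$.
\item Otherwise follow $\gamma$. Given the first lane, this case has probability at most $2/m$. So the mean defect is at most $(2/m)\,Cma\le Ca$.
\end{itemize}
For $b$ large and then $w$ large, the path has mean excess at least $-Ca$ per period. By Lemma \ref{fold}, $mn\,\delta_i(11w)\le Ca=Cn\,\delta(w)$. As $m$ is arbitrary, this is the second estimate in (\ref{two}).

Thus $\delta(11w)\le11^{-3}\delta(w)$ for all large multiples $w$ of $3$. Iterating this inequality contradicts the first estimate in (\ref{two}).\qed

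\end{document}
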